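\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Rapid and Finite-Time Stabilization of Reaction-Diffusion PDEs\\
by Static Boundary Output Feedback\\ in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that in dimension $n\ge2$ no observer is needed to stabilize a
reaction-diffusion equation from boundary measurements. The domain is any smooth
bounded one, the reaction coefficient is any bounded function, and actuation and
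sensing take place on an arbitrarily small open piece of the boundary. For every
rate $\omega\ge1$, a constant matrix acting on finitely many weighted averages of
the boundary flux gives decay at rate $\omega$ with overshoot $e^{C\sqrt\omega}$.
For every $T\in(0,1]$, a linear, time-invariant, memoryless boundary condition
brings all solutions exactly to zero at time $T$, with overshoot $e^{C/T}$. Both
overshoots are of optimal order. In one dimension static output feedback cannot
stabilize the equation when the reaction coefficient is large. The proof stores
the state of a dynamic controller in boundary layers of the plant itself.
\end{abstract}

\section*{Introduction}

This paper proves that an unstable reaction-diffusion equation on a domain of
dimension at least two can be stabilized at any rate, and even in finite time, by
a boundary law that depends only on the present value of a boundary measurement.
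The law is linear and time-invariant, and has no internal state.

The mechanism is as follows. Solutions of the stationary equation with rapidly
oscillating boundary values are thin boundary layers. They interact very weakly
with the rest of the state, and a nonlocal boundary condition can prescribe their
dynamics almost freely. When $n\ge2$ there are infinitely many such layers, so
they can serve as the memory of a controller. To exploit this, we first use null
controllability to design a closed-loop response that has finite duration and a
positive real Laplace transform. We realize this response by a dynamic
controller, and then move the controller state into the boundary layers. This
gives static laws of finite rank. A correction step and a Baire category argument
remove the remaining error and give exact extinction.

Our starting point is the work of Vazquez and Krstic~\cite{VK}. They stabilize
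the constant-coefficient equation on an $n$-ball, with Dirichlet actuation and
flux measurement on the whole sphere, by a backstepping controller and a PDE
observer. They list variable coefficients and other domains as open problems.
Backstepping has since been extended to radial coefficients~\cite{VZQK} and to
further geometries~\cite{Vazquez}. On general domains, output feedback designs
rely on observers or dynamic compensators; see~\cite{Curtain,Nambu,FLL,LMP,LZHP}.
The closest earlier result on static laws that we know is that of Lasiecka and
Triggiani~\cite{LT}. For Neumann actuation and measurement of the trace, they
obtain finite-rank static stabilization under rank conditions and an additional
invertibility condition on the traces of eigenfunctions, which they examine on
spheres and parallelepipeds. We need no condition of this kind. Rapid
stabilization with overshoot $e^{C\sqrt\omega}$ was obtained by state feedback in
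one dimension by Coron and Nguyen~\cite{CN}, and with distributed control in any
dimension by Xiang~\cite{Xiang}. The finite-time laws in those papers, and the
observer-based law in~\cite{SKV}, have time-varying gains. To our knowledge, both
theorems below are new.

Several ideas in the proof come from elsewhere. The description of boundary
conditions by operators on a space of null solutions is due to Vishik and
Grubb~\cite{Vishik,Grubb}. When that space is infinite-dimensional, it can be
used to give self-adjoint extensions prescribed spectrum in a gap~\cite{ABN}. Our
absorption of the controller state is an elementary instance of the principle
behind Voiculescu's theorem~\cite{Voiculescu}. We also use Sz.-Nagy's dilation
theorem~\cite{SNF}, quasicentral approximate units~\cite{Arveson}, the affine
(Youla) parametrization of closed loops~\cite{Vidyasagar}, and the passage from
resolvent bounds to semigroup bounds in~\cite{HS}. The category argument is
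modelled on one used for differential inclusions~\cite{Kirchheim}.

Section~\ref{sec-main} describes the plant and states the results.
Section~\ref{sec-lift} sets up the description of boundary conditions and closed
loops. The target response is designed in Section~\ref{sec-design} and realized
by static laws in Section~\ref{sec-real}. Section~\ref{sec-proofs} completes the
proofs, and Section~\ref{sec-concl} discusses what remains open.

\section{Main result}\label{sec-main}

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected open set with
$C^\infty$ boundary and outer normal $\nu$. Let $\Gamma\subset\partial\Omega$ be
nonempty and relatively open, and let $\lambda\in L^\infty(\Omega)$ be real. The
plant is
\begin{equation}\label{plant}
u_t=\Delta u+\lambda(x)u\quad\text{in }\Omega,\qquad
u=U\quad\text{on }\Gamma,\qquad u=0\quad\text{on }\partial\Omega\setminus\Gamma,
\end{equation}
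with input $U$, initial state $u_0$ and measurement
\begin{equation}
y=\partial_\nu u\big|_{\Gamma}.
\end{equation}
Up to a scaling of time, the setting of~\cite{VK} is the case in which $\Omega$
is a ball, $\Gamma=\partial\Omega$ and $\lambda$ is constant. We write
$\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of
$H=L^2(\Omega)$. The letter $C$ denotes constants that depend only on $\Omega$,
$\Gamma$ and $\lambda$.

A \emph{static law of finite rank} is a boundary condition
\begin{equation}\label{law}
U(t,x)=\sum_{i,j=1}^m k_{ij}\,b_i(x)\int_\Gamma b_j(\xi)\,y(t,\xi)\,d\xi ,
\end{equation}
with real constants $k_{ij}$ and real functions $b_i\in C_c^\infty(\Gamma)$. The
closed-loop operator is $\Delta+\lambda$, acting on the functions in
$H^2(\Omega)$ that satisfy the boundary conditions in (\ref{plant}) and
(\ref{law}).

\begin{theorem}\label{th1}
For every $T\in(0,1]$ and $\delta>0$ there is a law (\ref{law}) whose closed-loop
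operator generates an analytic semigroup on $H$, with
\begin{equation}\label{est1}
\|u(t)\|\le e^{Ct/T^2}\|u_0\|\quad(t\ge0),\qquad \|u(T)\|\le\delta\|u_0\|
\end{equation}
for all $u_0\in H$. In particular, for every $\omega\ge1$ there is a law
(\ref{law}) with
\begin{equation}\label{est2}
\|u(t)\|\le e^{C\sqrt\omega}\,e^{-\omega t}\|u_0\|\qquad(t\ge0).
\end{equation}
\end{theorem}

The constant in (\ref{est1}) does not depend on $\delta$. Thus the decay rate can
be made arbitrarily large without raising the bound on the peak of the transient.
By analyticity, the decay also holds in $H^2(\Omega)$ for $t\ge1$.

The operators of an analytic semigroup are injective, so these laws cannot reach
$\delta=0$. Laws of infinite rank can. Put $c_0=1+\|\lambda\|_{L^\infty}$, and
let $\Lambda$ be the Dirichlet-to-Neumann map of $-\Delta-\lambda+c_0$. Let $\cU$
be the closure of $C_c^\infty(\Gamma)$ in $H^{-1/2}(\partial\Omega)$. Its dual is
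the space $H^{1/2}(\Gamma)$ of restrictions to $\Gamma$. If $u,\Delta u\in H$,
then $u$ has a trace $U\in H^{-1/2}(\partial\Omega)$, and $y-\Lambda U$,
restricted to $\Gamma$, belongs to $H^{1/2}(\Gamma)$; see
Section~\ref{sec-lift}.

\begin{theorem}\label{th2}
For every $T\in(0,1]$ there is a real bounded linear operator
$\cK:H^{1/2}(\Gamma)\to\cU$ with the following property. The operator
$\Delta+\lambda$, acting on the functions $u\in H$ with $\Delta u\in H$ whose
trace $U$ belongs to $\cU$ and satisfies
\begin{equation}\label{law2}
U=\cK\,(y-\Lambda U),
\end{equation}
generates a strongly continuous semigroup on $H$. For all $u_0\in H$,
\begin{equation}
\|u(t)\|\le e^{Ct/T^2}\|u_0\|\quad(0\le t\le T),\qquad u(t)=0\quad(t\ge T).
\end{equation}
\end{theorem}

Condition (\ref{law2}) is a fixed linear relation between the input and the
measurement at the same instant. The peak is at most $e^{C/T}$, the order of the
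cost of open-loop null control. We do not claim that this closed loop has compact
resolvent, so Theorem~\ref{th2} does not bear on the nonexistence statement for
Volterra problems in~\cite{Biyarov}.

The next proposition shows that the overshoots and the restriction on $n$ are
sharp. It also shows that on a ball the law must couple different spherical
harmonics.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item[(i)] There are $\kappa,T_*>0$ such that every semigroup $S$ on $H$ whose
trajectories solve $u_t=\Delta u+\lambda u$ in $\Omega$ satisfies
$\sup_{t\le T}\|S(t)\|\ge e^{\kappa/T}$ whenever $T\le T_*$ and
$\|S(T)\|\le1/4$. In particular, $\|S(t)\|\le Me^{-\omega t}$ forces
$M\ge\min(e^{\sqrt\omega}/4,\,e^{\kappa\sqrt\omega})$ for $\omega\ge T_*^{-2}$.
\item[(ii)] Let $\Omega=(0,1)$, with actuation and measurement at both ends. If
$\lambda$ is a large enough constant, then for every real $2\times2$ matrix $K$
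the closed loop with $U=Ky$ has an eigenvalue with nonnegative real part.
\item[(iii)] Let $\Omega$ be a ball, $\Gamma=\partial\Omega$, and let $\lambda$
be a constant larger than the first Dirichlet eigenvalue of $-\Delta$. Then no
law (\ref{law}) that commutes with rotations is stabilizing.
\end{enumerate}
\end{proposition}

Theorem~\ref{th1} will follow from Propositions~\ref{target} and~\ref{realize}.
Theorem~\ref{th2} needs in addition the correction in Lemma~\ref{correct}.

\section{Boundary conditions and closed-loop responses}\label{sec-lift}

Let $L=-\Delta-\lambda+c_0$ with domain $H^2(\Omega)\cap H^1_0(\Omega)$. We use
the same letter for the differential expression. Then $L$ is self-adjoint,
$L\ge I$, $D(L^{1/2})=H_0^1(\Omega)$, and $R=L^{-1}$ is compact. Multiplying $u$
by $e^{-c_0t}$ turns (\ref{plant}) into $u_t+Lu=0$ and leaves (\ref{law}) and
(\ref{law2}) unchanged. Since $T\le1$, it suffices to prove the theorems for this
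equation. All spaces and operators that we construct are real. They are
complexified when Laplace transforms or resolvents are used.

\subsection{Lifting the boundary values}\label{sec-lifting}

We recall some standard facts~\cite{LM}. Let $h=\cD b$ be the solution of $Lh=0$
with trace $b$. The map $\cD$ is an isomorphism from $H^{-1/2}(\partial\Omega)$
onto $\{h\in H:Lh=0\}$, it sends smooth $b$ into $H^2(\Omega)$, and
\begin{equation}\label{green}
(\cD b,g)=-\langle b,\partial_\nu Rg\rangle\qquad(g\in H).
\end{equation}
Moreover $\Lambda=\partial_\nu\cD$. If $u\in H$ has $Lu=g\in H$ and trace $U$,
then $u=Rg+\cD U$, so that
$\partial_\nu u-\Lambda U=\partial_\nu Rg\in H^{1/2}(\partial\Omega)$. Define
\[
N=\cD\,\cU,\qquad D_0=\{\varphi\in D(L):\partial_\nu\varphi=0\text{ on }\Gamma\},
\]
and let $P$ be the orthogonal projection onto $N$. Then
\begin{equation}\label{facts}
N^\perp=LD_0,\qquad N\cap H_0^1(\Omega)=\{0\},\qquad \dim N=\infty .
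\end{equation}
The first identity follows from (\ref{green}), and the second from uniqueness for
the Dirichlet problem. The third is the only place where $n\ge2$ is used.

\begin{lemma}\label{bc}
Let $B=PBP$ be bounded on $H$. There is a bounded $\cK:H^{1/2}(\Gamma)\to\cU$
such that, for $u,g\in H$, one has $u=(R+B)g$ if and only if $Lu=g$, the trace
$U$ of $u$ is in $\cU$, and (\ref{law2}) holds.

Suppose that $B=\sum_{i,j\le m}\beta_{ij}(\cdot,h_j)h_i$, where the
$h_i=\cD b_i$ are orthonormal and $b_i\in C_c^\infty(\Gamma)$. The matrix
$M=(\int_\Gamma b_i\Lambda b_j)$ is positive definite. If $I-\beta M$ is
invertible, then the boundary condition is (\ref{law}) with
$(k_{ij})=-(I-\beta M)^{-1}\beta$, and $u\in H^2(\Omega)$.
\end{lemma}

\begin{proof}
The map $\cD:\cU\to N$ is an isomorphism. By (\ref{green}), its adjoint is
$\cD^*g=-\partial_\nu Rg|_\Gamma$, which vanishes on $N^\perp$ and maps $N$
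isomorphically onto $H^{1/2}(\Gamma)$. Hence $B=-\cD\cK\cD^*$ for a bounded
$\cK$, and the equation $\cD U=Bg$ is (\ref{law2}).

In the second case,
$M_{ij}=\int_\Omega\nabla h_i\cdot\nabla h_j+(c_0-\lambda)h_ih_j$, so $M$ is
positive definite. The equation $\cD U=Bg$ says that $U=\sum\alpha_ib_i$ with
$\alpha=-\beta(\mathbf y-M\alpha)$, where $\mathbf y_j=\int_\Gamma b_jy$. Solving
for $\alpha$ gives (\ref{law}).
\end{proof}

Everything in this subsection also holds with $L+c$ in place of $L$, for any
$c\ge0$. The set $D_0$ does not change.

\subsection{Responses}

A \emph{response} is a weakly continuous, exponentially bounded function
$F:[0,\infty)\to\mathcal L(H)$ such that both $X=F$ and $X=F^*$ satisfy
\begin{equation}\label{resp}
X(t)\varphi=\varphi-\int_0^tX(r)L\varphi\,dr\qquad(\varphi\in D_0,\ t\ge0).
\end{equation}
Since $D_0$ is dense, $F(0)=I$ and both $F$ and $F^*$ are strongly continuous. In
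terms of the Laplace transform, (\ref{resp}) means that for large $\re s$
\begin{equation}\label{respL}
\widehat F(s)(s+L)\varphi=\varphi,\qquad
\widehat F(s)^*(\bar s+L)\varphi=\varphi\qquad(\varphi\in D_0).
\end{equation}
One should think of $F(t)u_0$ as the plant state under a dynamic controller that
starts at rest. The identity for $F^*$ says that the input acts only on $\Gamma$,
and the identity for $F$ says that the controller sees only $\Gamma$. Convex
combinations of responses are responses.

If $B=PBP$ and $-(R+B)^{-1}$ generates a semigroup, then this semigroup is a
response, because $(R+B)L\varphi=\varphi=(R+B)^*L\varphi$ for $\varphi\in D_0$.

For $c\ge0$ and $\tau>0$, let $\cW(c,\tau)$ be the set of responses $F$ such that
\[
F(t)=0\quad(t\ge\tau),\qquad \re(\widehat F(s)f,f)\ge0\quad(\re s\ge c,\ f\in H).
\]
We shall use the following consequence of dissipativity. If $S$ is a semigroup
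with $\|S(t)\|\le e^{ct}$, then for $\re s>c$
\begin{equation}\label{diss}
\re(\widehat S(s)f,f)\ge(\re s-c)\max\big(\|\widehat S(s)f\|^2,\|\widehat S(s)^*f\|^2\big).
\end{equation}

\section{Design of a response of finite duration}\label{sec-design}

Let $S_\circ$ be the self-adjoint contraction semigroup generated by
$-(R+P)^{-1}$. It is a response, and it serves as a reference. Put
\[
q(s,f)=\re(\widehat S_\circ(s)f,f)=q(\bar s,f).
\]

\subsection{Null controls}

We use the following known result~\cite{FI,FZ}. For $b\in(0,1]$ there is a linear
map $f\mapsto U_f$ from $H$ to $L^2((0,b)\times\Gamma)$, of norm at most
$e^{C/b}$, such that the input $U_f$ steers the initial state $f$ to zero at time
$b$. In~\cite{FZ} this is stated for distributed controls. The boundary version
follows by enlarging $\Omega$ across $\Gamma$, placing the control in the added
part, and taking traces.

\begin{lemma}\label{null}
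For $a\in(0,1]$ there is a strongly continuous $\Phi:[0,\infty)\to\mathcal L(H)$,
vanishing for $t\ge a$, such that $\Phi^*$ satisfies (\ref{resp}) and
\begin{equation}\label{dom}
\|\widehat\Phi(s)^*f\|^2\le C_a\,q(s,f)\quad(\re s\ge1),\qquad C_a=e^{C/a}.
\end{equation}
\end{lemma}

\begin{proof}
Take $b=a/2$ and extend $U_f$ by zero to all times. Choose
$\rho\in C_c^\infty(0,b)$ with $\int\rho=1$, $|\rho|\le C/a$ and
$|\rho'|\le C/a^2$, and set
\[
h(t)=\int\rho(r)\,\cD U_{e^{-rL}f}(t-r)\,dr .
\]
The corresponding input is an average of inputs that wait until time $r$ and then
steer the state to zero. Hence it steers $f$ to zero by time $a$. We can move a
time derivative onto the smooth function $r\mapsto\rho(r)e^{-rL}f$, and
$\|Le^{-rL}\|\le1/r$. Choosing $\rho$ with support in $(b/2,b)$, we obtain
$h\in H_0^1(0,a;N)$ and $\|h'\|_{L^2}\le e^{C/a}\|f\|$.

The controlled state is $\Phi(t)f=w(t)+h(t)$, where $w'+Lw=-h'$ and $w(0)=f$. For
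$\varphi\in D_0$ we have $(h,L\varphi)=0$. Therefore
$(\Phi(t)f,\varphi)'=-(\Phi(t)f,L\varphi)$, which is (\ref{resp}) for $\Phi^*$.
Let $V(s)f$ be the Laplace transform of $h'$. Then $V(s)=PV(s)$ has norm at most
$e^{C/a}$ for $\re s\ge0$, and
$\widehat\Phi(s)=(s+L)^{-1}(I-V(s))+V(s)/s$. Consequently
\[
\|\widehat\Phi(s)^*f\|\le e^{C/a}\big(\|(s+L)^{-1}f\|+\|Pf\|/|s|\big).
\]
Put $u=\widehat S_\circ(s)f$ and $g=f-su$, so that $u=(R+P)g$. Then
\[
q(s,f)=\re s\,\|u\|^2+(Rg,g)+\|Pg\|^2\ge\|u\|^2+\|Rg\|^2+\|Pg\|^2 .
\]
The operators $L(s+L)^{-1}$ and $s(s+L)^{-1}$ are contractions. Hence
$\|(s+L)^{-1}f\|\le\|Rg\|+\|u\|$. Also $\|Pf\|/|s|\le\|Pg\|+\|u\|$. This proves
(\ref{dom}).
\end{proof}

\subsection{Cutting off the tail of a semigroup}

\begin{lemma}\label{tail}
Let $S$ be a semigroup that is a response, with $\|S(t)\|\le e^{ct}$, $c\ge0$.
Let $\tau>0$ and $a\in(0,1]$. There is a function $E$ such that $S-E$ is a
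response that vanishes for $t\ge\tau+3a$, and for $\re s>c$, $\re s\ge1$,
\begin{equation}\label{tailest}
|(\widehat E(s)f,f)|\le\frac Ca\,e^{-\tau\re s}\,\|S(\tau)\|
\left[\frac{\re(\widehat S(s)f,f)}{\re s-c}+C_a\,q(s,f)\right].
\end{equation}
On each interval $[0,t_1]$, the norm $\|E(t)\|$ is at most $\|S(\tau)\|$ times a
constant that depends on $a$, $c$ and $t_1$ but not on $S$.
\end{lemma}

\begin{proof}
Let $\theta$ be smooth, equal to $0$ on $[0,\tau]$ and to $1$ on
$[\tau+a,\infty)$, with $\int|\theta''|\le C/a$. Put $\Theta=\theta''S$. The
semigroup law gives the convolution identities $S*\Theta=\Theta*S=\theta'S$ and
$S*\Theta*S=\theta S$. With $\Phi$ from Lemma~\ref{null}, define
\begin{equation}\label{E}
E=(S-\Phi)*\Theta*(S-\Phi^*)
=\theta S-\Phi*(\theta'S)-(\theta'S)*\Phi^*+\Phi*\Theta*\Phi^* .
\end{equation}
The last three terms are supported in $[\tau,\tau+3a]$. So $E=S$ for
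$t\ge\tau+3a$. The bound on $\|E(t)\|$ follows from
$\|S(t)\|\le e^{c(t-\tau)}\|S(\tau)\|$ for $t\ge\tau$. Next,
\[
\widehat E(s)=\big(\widehat S(s)-\widehat\Phi(s)\big)\,\widehat\Theta(s)\,
\big(\widehat S(s)-\widehat\Phi(\bar s)^*\big).
\]
For $\varphi\in D_0$, the right factor annihilates $(s+L)\varphi$, and the
adjoint of the left factor annihilates $(\bar s+L)\varphi$. Thus $S-E$ satisfies
(\ref{respL}). Finally,
\[
|(\widehat E(s)f,f)|\le\|\widehat\Theta(s)\|\Big(\|\widehat S(s)f\|^2+\|\widehat S(s)^*f\|^2
+\|\widehat\Phi(\bar s)^*f\|^2+\|\widehat\Phi(s)^*f\|^2\Big),
\]
and $\|\widehat\Theta(s)\|\le Ca^{-1}e^{-\tau\re s}\|S(\tau)\|$. Now apply
(\ref{diss}) and (\ref{dom}).
\end{proof}

\begin{proposition}\label{target}
For $T\in(0,1]$ there are $c_1\in[1,C/T^2]$ and $F_\circ\in\cW(c_1,4T/5)$ such
that
\begin{equation}\label{margin}
\re(\widehat F_\circ(s)f,f)\ge\tfrac12\,q(s,f)\qquad(\re s\ge c_1).
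\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{tail} to $S_\circ$ with $c=0$ and $\tau=a=T/5$, and put
$F_\circ=S_\circ-E$. The right side of (\ref{tailest}) is at most
$Ca^{-1}e^{-a\re s}(1+C_a)\,q(s,f)$. This is at most $q(s,f)/2$ once
$\re s\ge C/a^2$, for a suitable $C$.
\end{proof}

\section{Realization by static laws}\label{sec-real}

This section is devoted to the proof of the following result.

\begin{proposition}\label{realize}
Let $F\in\cW(c,\tau)$. Then $\|F(t)\|\le e^{ct}$. There is a sequence of laws
(\ref{law}) whose closed loops generate analytic semigroups $S_k$, which are
responses, such that
\begin{enumerate}
\item[(i)] $\|S_k(t)\|\le e^{ct}$ for all $t\ge0$;
\item[(ii)] $S_k(t)\to F(t)$ in the weak operator topology for each $t\ge0$;
\item[(iii)] $\|S_k(\tau')\|\to0$ for each $\tau'>\tau$.
\end{enumerate}
\end{proposition}

We replace $L$ by $L+c$ and $F$ by $e^{-ct}F$, and redefine $R$, $\cD$, $\Lambda$
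and $N$ accordingly. So we may assume that $c=0$.

\subsection{A dynamic realization}

Extend $F$ to negative times by $F(-t)=F(t)^*$. The extension is continuous and
compactly supported, and its Fourier transform is
$\widehat F(i\sigma)+\widehat F(i\sigma)^*\ge0$. So it is a positive definite
function on $\mathbb R$. By Sz.-Nagy's theorem~\cite[Ch.~I, \S7]{SNF}, there is a
strongly continuous unitary group $W(t)$ on a separable Hilbert space containing
$H$ such that $F(t)=P_HW(t)|_H$. The construction works equally over the reals.
In particular, $\|F(t)\|\le1$.

Let $\cX_1$ be the closed span of the spaces $W(t)H$, $t\ge0$. Let $\cX_0$ be the
set of $\zeta\in\cX_1$ with $P_HW(t)\zeta=0$ for all $t\ge0$. Both subspaces are
invariant for $t\ge0$, and $\cX_0\perp H$. Write
\[
\cX=\cX_1\ominus\cX_0=H\oplus Z .
\]
The space $Z$ is the state space of the controller. The compression $\cS(t)$ of
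$W(t)$ to $\cX$ is a contraction semigroup with $P_H\cS(t)|_H=F(t)$. By
construction it has two properties:
\begin{enumerate}
\item[(a)] the spaces $\cS(t)H$, $t\ge0$, span a dense subspace of $\cX$;
\item[(b)] if $P_H\cS(t)\zeta=0$ for all $t\ge0$, then $\zeta=0$.
\end{enumerate}
Since $P_H\cS(r)\cS(\tau)\cS(t)|_H=F(r+\tau+t)=0$, these properties give
$\cS(\tau)=0$. The generator $\cG$ of $\cS$ is therefore invertible, and
$\cR=-\cG^{-1}=\int_0^\tau\cS(t)\,dt$ is accretive, that is,
$\re(\cR g,g)\ge0$ for all $g$. We extend $R$ by zero on $Z$.

\begin{lemma}\label{struct}
The operator $\cB=\cR-R$ vanishes on $N^\perp$, has range in $N\oplus Z$, and is
accretive. Here $N^\perp$ is the orthogonal complement of $N$ in $H$.
\end{lemma}

\begin{proof}
Let $\varphi\in D_0$. By (\ref{resp}),
\[
P_H\cS(t)(\cR L\varphi-\varphi)=\int_t^\infty F(r)L\varphi\,dr-F(t)\varphi=0 .
\]
So $\cR L\varphi=\varphi$ by (b). In the same way, (\ref{resp}) for $F^*$ shows
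that $\cR^*L\varphi-\varphi$ is orthogonal to every $\cS(t)H$, so it vanishes by
(a). Hence $\cB$ and $\cB^*$ vanish on $LD_0=N^\perp$. For $g\in N\oplus Z$ and
$g'\in N^\perp$ we now have
\[
0\le\re(\cR(g+g'),g+g')=\|R^{1/2}(g+g')\|^2+\re(\cB g,g).
\]
The set $R^{1/2}N^\perp=L^{1/2}D_0$ is dense in $H$, because $D_0$ contains
$C_c^\infty(\Omega)$. So the first term on the right can be made arbitrarily
small by the choice of $g'$.
\end{proof}

\subsection{Moving the controller state into the boundary layers}

By (\ref{facts}) and the Gram--Schmidt process, $N$ has an infinite orthonormal
basis $h_j=\cD b_j$ with $b_j\in C_c^\infty(\Gamma)$. Adding orthonormal bases of
$N^\perp$ and $Z$ gives a basis of $\cX$. For $k\ge1$ put $\eta=1/k$. We choose
three operators $Q$, $\Pi$ and $J$, all depending on $k$.

\emph{A finite-rank cutoff.} Let $\Pi_i$ be the projection onto the first $i$
basis vectors of $\cX$. For any bounded $A$, the commutators $[\Pi_i,A]$ tend to
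zero weakly in the Banach space of compact operators. The set
$\{\cS(t)\cR:0\le t\le\tau\}$ is norm compact, because $t\mapsto\cS(t)\cR$ is
Lipschitz. Apply Mazur's lemma to a finite net in this set, and recall that $R$
is compact. We obtain a finite convex combination $Q$ of the $\Pi_i$, $i\ge k$,
with
\begin{equation}\label{Q}
\|[Q,\cS(t)\cR]\|\le\eta^2\quad(0\le t\le\tau),\qquad\|QRQ-R\|\le\eta^2 .
\end{equation}
The operator $Q$ is diagonal, $0\le Q\le I$, and $Q\to I$ strongly as
$k\to\infty$. Let $\Pi$ be the projection onto the span of those basis vectors of
$N\oplus Z$ that $Q$ does not annihilate. It has finite rank, and
$Q\cB Q=\Pi Q\cB Q\Pi$.

\emph{A change of basis.} For $p\ge k$, let $J:\cX\to H$ be a unitary map that
fixes $N^\perp$ and $h_1,\dots,h_p$, and sends the remaining basis vectors of
$N\oplus Z$ bijectively onto $\{h_j:j>p\}$. It exists because $\dim N=\infty$. As
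$p\to\infty$ we have $J^*f\to f$ for each $f\in H$. Since $R$ is compact,
$J^*RJ\to R$ in norm. Fix $p$ so large that
\begin{equation}\label{J}
\|J^*RJ-R\|\le\eta^2 .
\end{equation}

For a number $\eta'\in[\eta,\eta+\eta^2]$, define
\[
B_k=J(Q\cB Q+\eta'\Pi)J^*,\qquad \cR_k=J^*(R+B_k)J=J^*RJ+Q\cB Q+\eta'\Pi .
\]
The operator $B_k$ has the finite-rank form in Lemma~\ref{bc}, with
$\beta=\beta_0+\eta'I$ for a fixed matrix $\beta_0$. Since $M$ is invertible,
$\det(I-\beta M)$ is a nonzero polynomial in $\eta'$. We choose $\eta'$ outside
its roots. Then $-(R+B_k)^{-1}$ is the closed-loop operator of a law (\ref{law}).

By Lemma~\ref{struct},
\begin{equation}\label{coer}
\re(\cR_kg,g)\ge\|R^{1/2}Jg\|^2+\eta\|\Pi g\|^2 .
\end{equation}
Thus $\cR_k$ is injective and has dense range. Also
$|\operatorname{Im}(\cR_kg,g)|\le\|B_k\|\|\Pi g\|^2$, so the numerical range of
$\cR_k$ lies in a sector of half-angle less than $\pi/2$. Hence
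$\cG_k=-\cR_k^{-1}$ generates an analytic contraction semigroup $\cS_k$. The
closed-loop semigroup is $S_k(t)=J\cS_k(t)J^*$. It is a response and satisfies
(i).

We have $\cR_k\to\cR$ strongly and $\|(I+\cR_k)^{-1}\|\le1$. Therefore
$(I-\cG_k)^{-1}=I-(I+\cR_k)^{-1}$ converges strongly to $(I-\cG)^{-1}$. By the
Trotter--Kato theorem, $\cS_k(t)\to\cS(t)$ strongly. Since $J^*f\to f$ for
$f\in H$, this gives (ii).

\subsection{Decay in operator norm}

Strong convergence does not imply (iii). For this we need a resolvent estimate.
Note first that (\ref{Q}) and (\ref{J}) give
\begin{equation}\label{close}
\|\cR_k-\cR Q^2-\eta\Pi\|\le4\eta^2 .
\end{equation}

\begin{lemma}\label{resolvent}
Let $\omega>0$. For all large $k$,
\[
\|\zeta\|\le2\tau e^{\omega\tau}\|(s-\cG_k)\zeta\|\qquad
(\zeta\in D(\cG_k),\ -\omega\le\re s\le1).
\]
\end{lemma}

\begin{proof}
Suppose not. Then along a subsequence there are points $s$ in the strip and unit
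vectors $\zeta$ such that $f=(s-\cG_k)\zeta$ has norm less than
$(2\tau e^{\omega\tau})^{-1}$. We suppress the index $k$, and we may assume that
$s$ stays bounded or that $|s|\to\infty$. Put $g=f-s\zeta$, so that
$\zeta=\cR_kg$ and $\|g\|=O(1+|s|)$. By (\ref{coer}),
\begin{equation}\label{energy}
\|R^{1/2}Jg\|^2+\eta\|\Pi g\|^2\le\re(\zeta,g)\le\|f\|+\omega=O(1).
\end{equation}

\emph{Step 1.} We claim that, along a further subsequence,
\begin{equation}\label{step1}
\eta|s|^2=O(1),\qquad\eta\,(1+|s|)\,\|(I-\Pi)g\|\to0 .
\end{equation}
This is clear if $s$ is bounded, so let $|s|\to\infty$. By (\ref{energy}), $RJg$
is bounded in $H_0^1(\Omega)$. We may assume that it converges in $H$ to some
$v\in H_0^1(\Omega)$. Also $R^{1/2}J\zeta=R^{1/2}J(f-g)/s\to0$, so $J\zeta\to0$
weakly. Now $J\zeta-RJg=B_kJg\in N$. Hence $v\in N$, and $v=0$ by (\ref{facts}).
It follows that
\[
\|(I-\Pi)\zeta\|=\|(I-\Pi)J^*RJg\|\to0 .
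\]
Thus $\|\Pi g\|/|s|\to1$ and $\|(I-\Pi)g\|/|s|\to0$. Together with
(\ref{energy}), this gives (\ref{step1}).

\emph{Step 2.} By (\ref{close}) and (\ref{step1}),
\[
\zeta=\cR Q^2g+\eta g+r,\qquad(1+|s|)\|r\|\to0,\qquad\eta\|g\|\to0,\qquad\eta s\to0 .
\]
In particular $\|\cR Q^2g\|\to1$. Substituting this expression for $\zeta$ in
$g+s\zeta=f$ gives
\begin{equation}\label{yos}
(I+\tilde s\,\cR Q^2)g=\tilde f,\qquad
\tilde s=\frac{s}{1+\eta s},\qquad\tilde f=\frac{f-sr}{1+\eta s}=f+o(1).
\end{equation}
Here $\re\tilde s=(\re s+\eta|s|^2)/|1+\eta s|^2\ge-\omega-o(1)$.

\emph{Step 3.} Define
\[
\Psi=\int_0^\tau Q^2e^{-\tilde stQ^2}\cS(t)\,dt .
\]
Since $0\le Q\le I$, we have $\|\Psi\|\le\tau e^{\omega\tau}+o(1)$. The strong
derivative of $\cS(t)\cR$ is $-\cS(t)$, and $\cS(\tau)=0$. Hence
\[
\int_0^\tau e^{-\tilde stQ^2}\big(\cS(t)+\tilde s\,Q^2\cS(t)\cR\big)\,dt=\cR .
\]
Using (\ref{Q}) to commute $Q^2$ with $\cS(t)\cR$, we get
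\[
\Psi(I+\tilde s\,\cR Q^2)=Q^2\cR+O(|s|\eta^2)=\cR Q^2+O\big((1+|s|)\eta^2\big).
\]
Apply this to $g$. The error is $O((1+|s|)^2\eta^2)$, which tends to zero by
(\ref{step1}). By (\ref{yos}), $\cR Q^2g=\Psi\tilde f+o(1)$. The norm of the left
side tends to $1$, and that of the right side is at most $1/2+o(1)$. This is a
contradiction.
\end{proof}

We can now prove (iii). Take $\omega$ so large that
$M_\omega=2\tau e^{\omega\tau}\ge1$, and then take $k$ large. The half-plane
$\re s\ge1$ lies in the resolvent set of $\cG_k$. The resolvent blows up at the
boundary of the resolvent set, so Lemma~\ref{resolvent} shows that this set
contains the half-plane $\re s\ge-\omega$, and that
$\|(s-\cG_k)^{-1}\|\le M_\omega$ there.

Write $\tau'=\tau+3b$. Let $\|\zeta\|=1$, $z(t)=\cS_k(t)\zeta$ and
$\chi(t)=\min(t/b,1)$. Then
$\widehat{\chi z}(s)=(s-\cG_k)^{-1}\widehat{\chi'z}(s)$. By the Paley--Wiener and
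Plancherel theorems,
\[
\|e^{\omega t}\chi z\|_{L^2(0,\infty)}\le M_\omega\|e^{\omega t}\chi'z\|_{L^2(0,\infty)}
\le M_\omega\, b^{-1/2}e^{\omega b}.
\]
Since $\|z(t)\|$ is nonincreasing, integration over $[\tau+2b,\tau']$ shows that
the left side is at least $b^{1/2}e^{\omega(\tau+2b)}\|z(\tau')\|$. Therefore
\[
\limsup_{k\to\infty}\|S_k(\tau')\|\le2\tau b^{-1}e^{-\omega b}.
\]
Letting $\omega\to\infty$ gives (iii) and completes the proof of
Proposition~\ref{realize}.

\section{Proof of closed-loop stability}\label{sec-proofs}

Fix $T\in(0,1]$, and take $c_1$ and $F_\circ$ from Proposition~\ref{target}. From
now on $L$, $R$ and $N$ are again those of Section~\ref{sec-lift}.

\subsection{Proof of Theorem~\ref{th1}}

Apply Proposition~\ref{realize} to $F_\circ\in\cW(c_1,4T/5)$ with $\tau'=T$.
Since $c_1\le C/T^2$, the $k$-th law satisfies (\ref{est1}) for large $k$. To
obtain (\ref{est2}), take $T=\omega^{-1/2}$ and $\delta=e^{-\omega T}$. If
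$t=jT+r$ with $j$ an integer and $0\le r<T$, then
\[
\|u(t)\|\le e^{-\omega jT}e^{C/T}\|u_0\|\le e^{(C+1)\sqrt\omega}e^{-\omega t}\|u_0\| .
\]

\subsection{Correcting a small tail}

Proposition~\ref{realize} approximates responses of finite duration by semigroups
with a small tail. The next lemma goes in the opposite direction. Its constants
do not depend on the size of the feedback gains, which allows the two steps to be
alternated.

\begin{lemma}\label{correct}
Let $c'>c\ge c_1$, $\tau\ge4T/5$ and $a\in(0,1]$. Let $S_k$ be semigroups that
are responses, with $\|S_k(t)\|\le e^{ct}$ and $\|S_k(\tau)\|\to0$. Then for
large $k$ there are $F_k\in\cW(c',\tau+3a)$ such that
$\|F_k(t)-S_k(t)\|\to0$ uniformly on bounded intervals.
\end{lemma}

\begin{proof}
Let $E_k$ be given by Lemma~\ref{tail}. By (\ref{tailest}), there are numbers
$\varepsilon_k\to0$, less than $1/2$ for large $k$, with
\[
|(\widehat E_k(s)f,f)|\le\varepsilon_k\big[\re(\widehat S_k(s)f,f)+q(s,f)\big]
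\qquad(\re s\ge c').
\]
Define
\[
F_k=(1-2\varepsilon_k)(S_k-E_k)+2\varepsilon_kF_\circ .
\]
This is a response, and it vanishes for $t\ge\tau+3a$. For $\re s\ge c'$ we have
$\re(\widehat S_k(s)f,f)\ge0$. With (\ref{margin}) this gives
\[
\re(\widehat F_k(s)f,f)\ge-(1-2\varepsilon_k)\varepsilon_k\,q(s,f)+\varepsilon_k\,q(s,f)\ge0 .
\]
The convergence follows from the last statement of Lemma~\ref{tail}.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}

Let $\cW_0$ be the union of the sets $\cW(c,\tau)$ with $c_1\le c<c_1+1$ and
$4T/5\le\tau<T$. It contains $F_\circ$. Its elements vanish for $t\ge T$ and
satisfy $\|F(t)\|\le e^{(c_1+1)t}$. Choose an orthonormal basis $(e_j)$ of $H$
contained in $D_0$. By (\ref{resp}), for each $j$ the functions
$t\mapsto F(t)e_j$, $F\in\cW_0$, have a common Lipschitz constant.

Let $\cW$ be the closure of $\cW_0$ under uniform convergence of each matrix
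entry $(F(t)e_i,e_j)$. By the Arzel\`a--Ascoli theorem, $\cW$ is a compact metric
space. Convergence in $\cW$ is the same as weak operator convergence at every
$t$. By dominated convergence in (\ref{resp}), the elements of $\cW$ are
responses. They obey the same bound and vanish for $t\ge T$. It remains to find a
semigroup among them.

For each $j$ and each rational $t\ge0$, the function $F\mapsto\|F(t)e_j\|$ is
lower semicontinuous on $\cW$. Its points of continuity therefore contain a dense
$G_\delta$ set. By Baire's theorem, there is a point $F_*\in\cW$ at which all
these functions are continuous. Weak convergence together with convergence of
norms is strong convergence. Hence
\begin{equation}\label{baire}
F_k\to F_*\text{ in }\cW\quad\Longrightarrow\quad
F_k(t)\to F_*(t)\text{ strongly for every rational }t\ge0 .
\end{equation}

Now let $F\in\cW(c,\tau)\subset\cW_0$. Choose $a>0$ with $\tau+4a<T$, and
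$c'\in(c,c_1+1)$. Proposition~\ref{realize} gives semigroups $S_k$ that converge
weakly to $F$ at every $t$, with $\|S_k(\tau+a)\|\to0$. Lemma~\ref{correct},
applied with $\tau+a$ in place of $\tau$, gives
$F_k\in\cW(c',\tau+4a)\subset\cW_0$ with
\begin{equation}\label{pair}
\sup_{0\le t\le2T}\|F_k(t)-S_k(t)\|\to0 .
\end{equation}
In particular $F_k\to F$ in $\cW$. Since $\cW_0$ is dense in $\cW$, a diagonal
choice gives $F_k\in\cW_0$ and semigroups $S_k$ such that $F_k\to F_*$ in $\cW$
and (\ref{pair}) holds.

By (\ref{baire}), $S_k(t)\to F_*(t)$ strongly for rational $t\in[0,2T]$, and
these operators are uniformly bounded. Hence $F_*(t+r)=F_*(t)F_*(r)$ for rational
$t,r\in[0,T]$. By strong continuity this holds for all $t,r\in[0,T]$. If $t$ or
$r$ exceeds $T$, both sides vanish. Thus $F_*$ is a strongly continuous
semigroup, with $F_*(T)=0$ and $\|F_*(t)\|\le e^{(c_1+1)t}$.

The generator $G$ of $F_*$ is invertible, and $-G^{-1}=\widehat F_*(0)$. The
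function $\widehat F_*$ is entire, so (\ref{respL}) holds at $s=0$. It shows that
$B=\widehat F_*(0)-R$ and $B^*$ vanish on $LD_0=N^\perp$. Thus
$G=-(R+B)^{-1}$ with $B=PBP$. By Lemma~\ref{bc}, $G$ is the operator $-L$ with a
boundary condition (\ref{law2}). Since $c_1\le C/T^2$, the theorem is proved.

\subsection{Proof of Proposition~\ref{sharp}}

(i) The argument is the usual one for the cost of fast controls;
compare~\cite{Miller}. Let $A=\Delta+\lambda$ with Dirichlet conditions. Fix
$f,\chi\in C_c^\infty(\Omega)$ with $\|f\|=1$ and $\chi=1$ near the support of
$f$. Testing the equation for $u(t)=S(t)f$ against $\chi e^{(T-t)A}f$ gives
\[
(u(T),f)=(f,e^{TA}f)+\int_0^T\big(u(t),[\Delta,\chi]e^{(T-t)A}f\big)\,dt .
\]
The coefficients of $[\Delta,\chi]$ vanish near the support of $f$. The
Davies--Gaffney estimates for $e^{rA}$ and its gradient therefore give
$\|[\Delta,\chi]e^{rA}f\|\le Ce^{-\kappa/r}$ for $0<r\le1$ and some $\kappa>0$.
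For small $T$ we have $(f,e^{TA}f)\ge3/4$. Hence
$1/2\le CTe^{-\kappa/T}\sup_{t\le T}\|S(t)\|$, which proves the first claim. For
the second, take $T=\omega^{-1/2}$.

(ii) Put $\mathsf C(z)=\cosh\sqrt z$ and $\mathsf S(z)=\sinh\sqrt z/\sqrt z$. A
direct computation shows that $z+\lambda$ is a closed-loop eigenvalue exactly
when $z$ is a zero of
\[
d(z)=\mathsf S(z)-(\operatorname{tr}K)\,\mathsf C(z)+(\det K)\,z\mathsf S(z)+K_{12}+K_{21}.
\]
This is a nonconstant element of the four-dimensional space
$\mathcal V=\operatorname{span}\{1,\mathsf C,\mathsf S,z\mathsf S\}$, which
consists of entire functions of order at most $1/2$ and does not contain $z$.

Suppose that $\lambda_k\to\infty$ and that all zeros of $d_k$ lie in
$\re z<-\lambda_k$. By Hadamard's theorem, $d_k(z)/d_k(0)=\prod_j(1+z/z_j)$ with
$\re z_j>\lambda_k$, and the product is not empty. The sum
$\sigma_k=\sum_j1/z_j$ is real and positive, and
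$\sum_j|z_j|^{-2}\le\sigma_k/\lambda_k$. Hence
\[
\log\big(d_k(z)/d_k(0)\big)=\sigma_k\big(z+O(|z|^2/\lambda_k)\big)\qquad(|z|\le\lambda_k/2).
\]
After normalization in $\mathcal V$, a subsequence of $d_k$ converges to a
nonzero function. The limit has no zeros by Hurwitz's theorem, so it is constant.
Thus $\sigma_k\to0$, and $(d_k/d_k(0)-1)/\sigma_k\to z$ locally uniformly. This
puts $z$ in $\mathcal V$, a contradiction.

(iii) A law that commutes with rotations multiplies constant functions by a real
number $\mu$. For radial functions it is therefore the self-adjoint condition
$u=\mu\,\partial_\nu u$. By the Rayleigh principle, the lowest radial eigenvalue
of $-\Delta$ under this condition is at most the first Dirichlet eigenvalue. So
the closed loop has a growing radial mode.

\section{Conclusion}\label{sec-concl}

In dimension two and higher, a reaction-diffusion equation that is actuated and
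measured on the same piece of the boundary needs neither an observer nor
time-varying gains. Static laws of finite rank reach every decay rate, and static
laws of infinite rank give extinction in any prescribed time. In both cases the
overshoot has the best order that any boundary control can achieve.

These are existence results. We give no bound on the rank $m$ or on the gains
$k_{ij}$, and we make no claim about robustness to delay or noise. The proof of
Theorem~\ref{th2} is not constructive. It would be useful to find the smallest
rank needed for a given rate, and explicit laws on the ball. The argument also
depends on the same boundary layers being both driven and measured. It leaves
open whether static stabilization is always possible when the actuators and
sensors occupy disjoint parts of the boundary.

\end{document}
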